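# The limit of the random multi-dimensional assignment problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $k\ge3$ the optimal cost of the random $k$-dimensional axial assignment problem, multiplied by $n^{k-2}$, converges to a constant $c_k$. The cavity formula of Martin, Mézard and Rivoire is a lower bound on $c_k$ in every dimension. For every $k\ge7$ we prove that it is exact, and we establish the freezing transition that they predicted.

## 1. Introduction

Give the elements of $[n]^k$ independent $\mathrm{Exp}(1)$ costs. An *axial assignment* is a set of $n$ elements, no two of which agree in any coordinate. Equivalently, it is a perfect matching of the complete $k$-partite $k$-uniform hypergraph. Let $C_n$ be $n^{k-2}$ times the minimum cost of an assignment.

**Previous results.** For $k=2$, Aldous [1] proved that $C_n\to\zeta(2)$. For $k\ge3$, a first moment calculation gives $C_n\ge e^{k-2}-o(1)$ with high probability (whp) [11]. Frieze and Sorkin [8] proved $C_n=O(\log n)$ whp. They asked for the true growth rate and wondered whether there is an analogue of $\zeta(2)$. Frankston, Kahn, Narayanan and Park [6] proved $\mathbb E C_n=\Theta(1)$, with an unspecified constant in the upper bound. To my knowledge, convergence was not known for any $k\ge3$. The recent proof of the Mézard–Parisi formula for $K$-SAT and diluted spin glasses [13] concerns a different class of models.

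In 2004, Martin, Mézard and Rivoire [11] predicted the limit by the non-rigorous cavity method. For a temperature $\theta>0$, let $\Pi_\theta$ be the Poisson process on $(0,1)$ with intensity $\theta\,d\lambda/\lambda$, and put
$$\ell(x)=\int_0^1\log(1+\lambda x)\,\frac{d\lambda}{\lambda}=-\mathrm{Li}_2(-x).$$
With subscripts denoting independent copies, their cavity equation and replica-symmetric free energy are
$$X\overset d=\Big(\sum_{\lambda\in\Pi_\theta}\lambda X_{\lambda,1}\cdots X_{\lambda,k-1}\Big)^{-1},\tag{1}$$
$$f_{\rm RS}(\theta)=k\theta\,\mathbb E\log X+(k-1)\theta^2\,\mathbb E\,\ell(X_1\cdots X_k).\tag{2}$$
They conjectured that the system freezes at the temperature $\theta_s$ where $f_{\rm RS}$ is maximal, that is, where its entropy vanishes, and that $C_n\to f_{\rm RS}(\theta_s)$. Their numerical values are $3.126$ for $k=3$ and $7.703$ for $k=4$.

**New results.**

**Theorem 1.** *For every $k\ge3$ there is a constant $c_k$ such that $C_n\to c_k$ in $L^1$. For every $\theta>0$ and every random variable $X>0$ with $\mathbb EX+\mathbb E|\log X|<\infty$,*
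$$c_k\ge-\theta^2\,\mathbb E\,\ell(X_1\cdots X_k)-k\theta J(X),\tag{3}$$
*where*
$$J(X)=\int_0^\infty\big(e^{-t}-L(t)+L(t)\log L(t)\big)\frac{dt}t,\qquad L(t)=\mathbb Ee^{-t/X}.$$
*If $X$ solves (1), the right side of (3) equals (2).*

Taking the constant $X=e^{(2-k)/k}$ and optimizing over $\theta$ gives
$$c_k\ge1/\ell(e^{2-k}).\tag{4}$$
For example, $c_3>2.95$ and $c_4>7.63$.

**Theorem 2.** *Let $k\ge7$ and $\theta_0=0.85\,e^{k-2}$. For each $\theta\ge\theta_0$, equation (1) has exactly one solution with $\mathbb EX^2\le1.2(\mathbb EX)^2<\infty$. With $f_{\rm RS}$ evaluated at this solution,*
$$c_k=\max_{\theta\ge\theta_0}f_{\rm RS}(\theta).$$
*There is $\theta_s>\theta_0$ such that the free energy $f$ defined in Section 2 satisfies $f(\theta)=f_{\rm RS}(\max\{\theta,\theta_s\})$ for all $\theta>0$. As $k\to\infty$,*
$$c_k=e^{k-2}+\tfrac14+O(k^2e^{-k}).$$

For $3\le k\le6$ we obtain convergence and the lower bound, but we do not prove equality with the predicted value.

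**Methods and credit.** The expected effect of adding a vertex is concave in the intensity of its edges. This allows an interpolation in the style of [4, 7, 9, 14]. We complete almost perfect matchings using [6] and the maximal-link argument of [2]. For Theorem 2 we follow Talagrand's strategy for the $p$-spin model [15]: exclude large overlaps by counting, then prove a contraction. We implement it with pinning [5, 12] and the Aizenman–Sims–Starr scheme [3]. We use the Mecke formula, the Poincaré inequality and the differentiation formula for Poisson processes; see [10].

## 2. A soft model and two interpolations

For real $n>0$, let $G_n$ have $k$ parts of independent $\mathrm{Poisson}(n)$ sizes. Each transversal $k$-tuple carries parallel edges whose weights $w_e$ form a Poisson process of rate $n^{1-k}$ on $(0,\infty)$. Define $G'_n$ in the same way with exactly $\lfloor n\rfloor$ vertices per part. For integer $n$, the minimum weight of a perfect matching of $G'_n$ has the law of $nC_n$.

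Call $\lambda_e=e^{-w_e/\theta}$ the *activity* of $e$. Let $u(M)$ be the number of vertices that a matching $M$ leaves uncovered. For $0<\varepsilon<1$ put
$$Z(G)=\sum_M\varepsilon^{u(M)}\prod_{e\in M}\lambda_e,$$
and write $\langle\cdot\rangle$ for the associated Gibbs probability. For a vertex set $S$,
$$Q(S):=\frac{Z(G-S)}{Z(G)}=\varepsilon^{-|S|}\langle S\text{ is uncovered}\rangle\le\varepsilon^{-|S|}.$$
Adding an edge $e$ multiplies $Z$ by $1+\lambda_eQ(e)$. Adding a vertex $v$ with its edges multiplies $Z$ by $\varepsilon+\sum_{e\ni v}\lambda_eQ(e\setminus v)$.

These bounds justify all differentiations below. They give $\mathbb E|\log Z(G_n)-\log Z(G'_n)|=O(\sqrt n)$ in the natural coupling. By the Poincaré inequality they also give $\operatorname{Var}\log Z(G'_n)=O(n)$.

Given $G$, the numbers $\lambda_eQ(e\setminus v)$ at a new vertex form a Poisson process, with intensity $\nu$ say. Since $\log x=\int_0^\infty(e^{-t}-e^{-tx})\,dt/t$, the expected increase in $\log Z$ is
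$$F(\nu)=\int_0^\infty\big(e^{-t}-e^{-\varepsilon t-\psi_\nu(t)}\big)\frac{dt}t,\qquad \psi_\nu(t)=\int(1-e^{-tz})\,\nu(dz).$$
As $\psi_\nu$ is linear in $\nu$, **the functional $F$ is concave**.

**Lemma 3.** *The function $P(n)=\mathbb E\log Z(G_n)$ is superadditive.*

*Proof.* Let $n=n_1+n_2$. Give each vertex $v$ one of three types $\gamma(v)\in\mathbb R^2$:
$$\gamma^0=(1/n,1/n),\qquad\gamma^1=(1/n_1,0),\qquad\gamma^2=(0,1/n_2).$$
Put edges on $(v_1,\dots,v_k)$ at rate $\sum_{i=1}^2n_i\prod_j\gamma_i(v_j)$. At time $s\in[0,1]$, each part has Poisson numbers of vertices of the three types, with means $sn$, $(1-s)n_1$ and $(1-s)n_2$. At $s=0$ this is the disjoint union of $G_{n_1}$ and $G_{n_2}$, and at $s=1$ it is $G_n$.

Let $\nu^i_j$ be the intensity for a new vertex of type $\gamma^i$ in part $j$. It is linear in the type, so $n\nu^0_j=n_1\nu^1_j+n_2\nu^2_j$. By concavity,
$$\frac d{ds}\mathbb E\log Z=\sum_j\mathbb E\big[nF(\nu_j^0)-n_1F(\nu_j^1)-n_2F(\nu_j^2)\big]\ge0.\qquad\square$$

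Since $kn\log\varepsilon\le P(n)\le\theta n$, Fekete's lemma shows that $n^{-1}\log Z$ converges in $L^1$ to a constant $\varphi(\theta,\varepsilon)$, for both $G_n$ and $G_n'$. As in [11], we then forbid uncovered vertices by setting
$$\varphi(\theta)=\lim_{\varepsilon\downarrow0}\varphi(\theta,\varepsilon)=\inf_\varepsilon\varphi(\theta,\varepsilon),\qquad f(\theta)=-\theta\varphi(\theta).$$

**Lemma 4.** *The free energy $f(\theta)$ is at least the right side of (3). If $X$ solves (1), that expression equals (2).*

*Proof.* The integral $J(X)$ converges because $\mathbb E|\log X|<\infty$ and $L(t)\le\mathbb EX/t$.

At time $s\in[0,1]$ take $\mathrm{Poisson}(sn)$ vertices per part. For each $I\subseteq[k]$, and each tuple with one vertex from every part in $I$, put edges on that tuple at rate $n^{1-|I|}(1-s)^{k-|I|}$. Multiply the activity of each such edge by $k-|I|$ fresh copies of $X$.

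At $s=1$ we have $G_n$. At $s=0$ there are only empty edges, which conflict with nothing, so $\mathbb E\log Z=n\theta\,\mathbb E\ell(X_1\cdots X_k)$.

Let $\nu_j$ be the intensity for a new vertex in part $j$. For $j\notin I$, that vertex is joined to each $I$-tuple at rate $n^{-|I|}(1-s)^{k-|I|-1}$. Differentiating the vertex and edge intensities therefore gives
$$\frac d{ds}\mathbb E\log Z=n\sum_j\mathbb E\Big[F(\nu_j)-\int\mathbb E_X\log(1+zX)\,\nu_j(dz)\Big].$$
For any $\nu$,
$$\int\mathbb E\log(1+zX)\,\nu(dz)=\int_0^\infty\psi_\nu(t)L(t)\,\frac{dt}t.\tag{5}$$
Apply the inequality $-e^{-y}-yL\le-L+L\log L$ with $y=\varepsilon t+\psi_{\nu_j}(t)$. It shows that each bracket is at most $J(X)+\varepsilon\mathbb EX$. Integrate over $s$ and let $\varepsilon\downarrow0$.

If $X$ solves (1), then $-\log L=\psi_\nu$, where $\nu$ is the intensity of the summands in (1). By (5), $J(X)=-\mathbb E\log X-\theta\,\mathbb E\ell(X_1\cdots X_k)$, which gives (2). $\square$

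## 3. Proof of Theorem 1

A random subset $N$ of a finite set is *$\kappa$-spread* if $\mathbb P(S\subseteq N)\le\kappa^{-|S|}$ for all $S$. We use the following result.

**Theorem** ([6, Theorem 1.7]). *There is an absolute constant $K$ with the following property. Suppose that $N$ is $\kappa$-spread and $|N|\le s$. Give the ground set independent uniform $[0,1]$ weights. Then the minimum weight of a set in the support of $N$ has expectation at most $Ks/\kappa$.*

Since $-\log(1-x)\le2x$ on $[0,1/2]$, Markov's inequality gives the following for $\mathrm{Exp}(1)$ weights, provided $Ks/(\kappa\beta)\le1/2$:
$$\mathbb P\big(\text{minimum weight}>2Ks/(\kappa\beta)\big)\le\beta.\tag{6}$$

A uniformly random assignment is $(n/e)^{k-1}$-spread. So $\mathbb P(C_n>K_1)\le1/2$ for some constant $K_1$ and all large $n$. An $\mathrm{Exp}(1)$ variable has the law of $i$ times the minimum of $i$ independent copies. Hence $\mathbb P(C_n>iK_1)\le2^{-i}$, and $(C_n)$ is uniformly integrable.

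Put $a(\theta)=\log\theta-(k-1)$.

**Lemma 5.** *The function $f$ is finite, continuous and nonincreasing, and $c:=f(0+)$ is finite. Moreover:*

1. *$a-\varphi$ is nonnegative and nonincreasing.*
2. *Whp $G_n'$ has a matching with $u(M)=o(n)$ and $w(M)\le(c+o(1))n$.*
3. *For each $\delta>0$ there is $\eta>0$ such that, whp, every matching of $G_n$ or $G'_n$ with $u(M)\le\eta n$ has $w(M)\ge(c-\delta)n$.*

*Proof.* We have $\varphi\le\theta$, and $Z(G'_n)\ge e^{-nC_n/\theta}$ gives $f\le K_1$. With $\varepsilon=e^{-b/\theta}$,
$$Z=\sum_Me^{-(w(M)+bu(M))/\theta}.$$
For fixed $b$, $\log Z$ is convex in $1/\theta$ and $-\theta\log Z$ is nonincreasing in $\theta$. Both properties survive the limits $n\to\infty$ and $b\to\infty$. This proves the first sentence.

(1) Lemma 4 with $X=\theta^{-1/k}$ and $\ell(x)\le x$ gives $\varphi\le a$. Next, take $G'_n$ at temperature $t\theta$, where $t>1$, and keep each edge with probability $1/t$. The remaining activities are those of the model at temperature $\theta$. Since $|M|=n-u(M)/k$, Jensen's inequality gives $\varphi(\theta,\varepsilon)\le\varphi(t\theta,\varepsilon t^{1/k})-\log t$.

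(2) Let $\mathcal H=\min_M(w(M)+bu(M))$. For $\theta<1$,
$$Z\le e^{-(1/\theta-1)\mathcal H}\prod_e(1+e^{-w_e}).$$
Whp the product is at most $e^{n+o(n)}$, so $(1-\theta)\mathcal H/n\le c+\theta+o(1)$. Let $\theta\to0$ and $b\to\infty$ slowly.

(3) Such a matching gives $Z\ge\varepsilon^{\eta n}e^{-w(M)/\theta}$. Choose $\theta,\varepsilon$ with $-\theta\varphi(\theta,\varepsilon)>c-\delta/2$, and then choose $\eta$ small. $\square$

By part 3, $C_n\ge c-o(1)$ whp. For the upper bound we must complete an almost perfect matching. Matching one prescribed small leftover set is far too expensive. We therefore construct a spread family of possible leftover sets.

**Lemma 6.** *Whp $C_n\le c+o(1)$.*

*Proof.* Fix a small $\delta>0$, and put $\rho=\delta^{1/4}$ and $h=\lfloor\delta n\rfloor$. Write the costs as $\min\{\xi/(1-\rho),\xi'/\rho\}$, where $\xi,\xi'$ are independent $\mathrm{Exp}(1)$ arrays.

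Let $\eta\to0$ slowly. Call a set $H_0$ with $h$ vertices in each part *good* if its complement has a matching $M(H_0)$ that misses at most $\eta n$ further vertices and has $\xi$-cost at most $(c+\eta)(n-h)^{2-k}$. By Lemma 5(2) and Markov's inequality, whp at least half of all sets $H_0$ are good. Fix such a $\xi$.

Choose a good $H_0$ uniformly, and let $H\supseteq H_0$ be the set of all vertices not covered by $M(H_0)$. Every set $B$ satisfies $\mathbb P(B\subseteq H_0)\le2\delta^{|B|}$. Summing over the possible values of $A\cap H_0$ gives
$$\mathbb P(A\subseteq H)\le2(2\delta)^{|A|}\delta^{-\eta n}\quad\text{for every }A.$$
Choose an inclusion-maximal $A$ with $\mathbb P(A\subseteq H)\ge(4\delta)^{|A|}$; the empty set satisfies this inequality. The last display gives $|A|=o(n)$. From now on, condition on $A\subseteq H$. By maximality,
$$\mathbb P(B\subseteq H)\le(4\delta)^{|B|}\quad\text{whenever }B\cap A=\emptyset.$$

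The set $H$ has the same number of vertices in every part. Split it into $k$ balanced blocks, each with at least $h/(2k)$ vertices per part, placing the vertices of $A$ from part $j$ in block $j$. Let $N$ be the union of independent uniform perfect matchings of the blocks. Each edge of $N$ has at least $k-1$ vertices outside $A$. So $N$ contains any $i$ given edges with probability at most
$$(4\delta)^{(k-1)i}(2ek/h)^{(k-1)i}\le(9ek/n)^{(k-1)i}.$$

Also $|N|\le2\delta n$. By (6), with probability at least $1-\sqrt\delta$ some $N$ in the support has $\xi'$-cost $O_k(\sqrt\delta\,n^{2-k})$. This $N$ completes one of the matchings $M(H_0)$, so
$$C_n\le\frac{(c+o(1))(1-\delta)^{2-k}}{1-\rho}+O_k(\delta^{1/4}).$$
Let $\delta\to0$. $\square$

Thus $C_n\to c$ in probability, and in $L^1$ by uniform integrability. Since $c\ge f(\theta)$, Lemma 4 completes the proof of Theorem 1, with $c_k=c$. $\blacksquare$

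## 4. Poisson sums and the cavity equation

From now on $k\ge7$ and $\theta\ge\theta_0\ge126.15$.

A *Poisson sum with mark $Y\ge0$* is a variable $W=\varepsilon+\sum_{\lambda\in\Pi_\theta}\lambda Y_\lambda$, where now $\varepsilon\ge0$. Write $\mathbb Ee^{-tW}=e^{-\psi(t)}$. Then
$$t\psi'(t)=\varepsilon t+\theta\,\mathbb E(1-e^{-tY}).\tag{7}$$
In particular, $\psi'$ is nonincreasing and $t\psi'(t)$ is nondecreasing.

For an integer $p<r$, put $\Gamma_p(r)=\prod_{i=1}^p(1-i/r)^{-1}$. From $\mathbb EW^{-p}=\int t^{p-1}e^{-\psi(t)}\,dt/(p-1)!$ we get, for any $\omega>0$,
$$\psi'(t)\ge\frac{\omega}{1+t\omega/r}\ \text{ for all }t\quad\Longrightarrow\quad\mathbb EW^{-p}\le\Gamma_p(r)\,\omega^{-p}.\tag{8}$$

Suppose that $\mathbb EY=y>0$ and $\mathbb EY^2\le By^2$. By $1-e^{-x}\ge x/(1+x)$ and Cauchy–Schwarz,
$$\psi'(t)\ge\varepsilon+\theta\,\mathbb E\frac Y{1+tY}\ge\varepsilon+\frac{\theta y}{1+tBy}.$$
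Hence, with $\omega=\mathbb EW=\varepsilon+\theta y$,
$$\mathbb EW^{-p}\le\Gamma_p(\theta/B)\,\omega^{-p}.\tag{9}$$

Put $r_0=\theta/1.2^{k-1}$. The following estimates are tightest at $k=7$, $\theta=\theta_0$, where $r_0>42.2$:
$$r_0\ge7(k-1),\qquad\frac{(k-1)^2}{r_0}\le0.86,\qquad\Gamma_4(r_0)+\frac{10\,\Gamma_6(r_0)}{r_0}\le2.$$
Also, $\Gamma_2(r)\le1+3.2/r\le1.08$ for $r\ge40$.

**Lemma 7.** *Let $(X_i,X_i')$, $1\le i<k$, be independent pairs of nonnegative variables. Suppose that all these variables have mean $m$ and second moment at most $1.2m^2$, and that $\mathbb E(X_i-X_i')^2\le dm^2$. Let $W,W',V_1,\dots,V_4$ be Poisson sums on the same $\Pi_\theta$, with the same $\varepsilon$ and jointly distributed marks. Suppose that $W,W'$ have marks $Y=\prod X_i$ and $Y'=\prod X_i'$, and that the marks $Y_i$ of the $V_i$ have mean $y=m^{k-1}$ and second moment at most $1.2^{k-1}y^2$. Then, with $\omega=\varepsilon+\theta y$,*
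$$\mathbb E\frac{(W-W')^2}{V_1V_2V_3V_4}\le\frac{0.86\,d}{\omega^2}.$$

*Proof.* Write $1/\prod V_i=\int_{\mathbb R_+^4}e^{-\sum t_iV_i}\,dt$. Tilting by $e^{-\sum t_iV_i}$ multiplies the intensity $\nu$ of the marked process by $e^{-g}$, where $g=\lambda\sum t_iY_i$. Put $h=\lambda(Y-Y')$, so that $\int h\,d\nu=0$. The tilted second moment of $W-W'$ is
$$\int h^2e^{-g}d\nu+\Big(\int h(e^{-g}-1)\,d\nu\Big)^2\le\Big(\int h^2d\nu\Big)\Big(1+\int g^2d\nu\Big).$$
Telescoping the product gives
$$\int h^2d\nu=\frac\theta2\,\mathbb E(Y-Y')^2\le\frac{(k-1)^2d\,\omega^2}{2r_0}.$$
Also $\int g^2d\nu\le\omega^2(\sum t_i)^2/(2r_0)$.

The integral of $(\sum t_i)^2e^{-\sum t_iV_i}$ is a sum of 20 monomials of degree 6 in the $1/V_i$, counted with multiplicity. By Hölder's inequality and (9), the required expectation is at most
$$\frac{(k-1)^2d}{2r_0\omega^2}\Big(\Gamma_4(r_0)+\frac{10\,\Gamma_6(r_0)}{r_0}\Big).\qquad\square$$

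Let $\mathcal S(\theta,\varepsilon)$ be the set of $k$-tuples of laws of independent variables $X_1,\dots,X_k$ such that:

- they have a common mean $m>0$ and second moments at most $1.2m^2$;
- $X_j\overset d=1/W_j$, where $W_j$ is the Poisson sum with mark $\prod_{i\ne j}X_i$.

On this set define
$$\mathcal B=\sum_j\mathbb E\log W_j-(k-1)\theta\,\mathbb E\ell(X_1\cdots X_k).$$

**Lemma 8.** *The set $\mathcal S(\theta,0)$ has exactly one element, and its $k$ laws are equal. Let $p(\theta)=-f_{\rm RS}(\theta)/\theta$ be its value of $\mathcal B$. As $(\theta',\varepsilon)\to(\theta,0)$ with $\theta'\ge\theta_0$, all values of $\mathcal B$ on $\mathcal S(\theta',\varepsilon)$ tend to $p(\theta)$. In particular $p$ is continuous. Moreover,*
$$\theta\,(a(\theta)-p(\theta))\le\tfrac14+1.5k^2/\theta<0.9.\tag{10}$$

*Proof.* **Uniqueness.** Take $\varepsilon=0$. Consider $k$-tuples of laws on $[0,\infty)$ with mean 1 and second moment at most $1.2$. They form a complete space under the maximum of the quadratic Wasserstein distances.

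Map such a tuple to the laws of $\hat U_j=U_j/\mathbb EU_j$, where $U_j=\theta/W_j$. We have $\mathbb EU_j\ge1$ by Jensen's inequality and $\mathbb EU_j^2\le1.08$ by (9). So the map preserves the space.

Couple two inputs optimally, at squared distance $d$. By Lemma 7, $D=U_j-U_j'$ has $\mathbb ED^2\le0.86d$. Since $\hat U_j-\hat U'_j=(D-\hat U_j'\,\mathbb ED)/\mathbb EU_j$,
$$\|\hat U_j-\hat U'_j\|_2\le\|D-\mathbb ED\|_2+|\mathbb ED|\,\|\hat U'_j-1\|_2\le\|D\|_2\|\hat U'_j\|_2\le\sqrt{0.93\,d}.$$
The map therefore has a unique fixed point, and its laws are equal by symmetry. Multiplying all inputs by $m$ multiplies $1/W_j$ by $m^{1-k}$. So exactly one common rescaling of the fixed point lies in $\mathcal S(\theta,0)$.

**Continuity.** On $\mathcal S(\theta',\varepsilon)$, Jensen's inequality and (9) give $1\le m\omega=\varepsilon m+\theta'm^k\le2$. Thus $m$ and $\omega$ stay bounded away from $0$ and $\infty$, and $\mathbb EX_j^6$ and $\mathbb EX_j^{-1}$ stay bounded. By uniform integrability, every subsequential weak limit lies in $\mathcal S(\theta,0)$, and $\mathcal B$ converges.

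**The estimate.** At the solution put $\Xi=X_1\cdots X_k$ and $z=m\omega=\theta m^k\le2$. The Mecke formula gives
$$1=\mathbb E\sum_\lambda\lambda Y_\lambda/W=\theta\,\mathbb E\log(1+\Xi).$$
By Jensen's inequality, $z\ge\theta(e^{1/\theta}-1)\ge1+1/(2\theta)$. Differentiation shows that $\ell(x)\le(x+\log(1+x))/2$, so $\theta\,\mathbb E\ell(\Xi)\le(z+1)/2$. Since $\omega^k=\theta z^{k-1}$,
$$p-a\ge(k-1)\Big(\log z-\frac{z-1}2\Big)-k\,\mathbb E\log\frac\omega W.\tag{11}$$
The bracket is increasing on $[1,2]$, so it is at least $1/(4\theta)-1/(8\theta^2)$.

Put $\chi=\omega^2\,\mathbb EX^2\ge\mathbb EX^2/m^2$. Using $0\le\omega t-\psi(t)\le t^2\operatorname{Var}(W)/2$, we get
$$\mathbb E\log\frac\omega W=\int_0^\infty(e^{-\psi(t)}-e^{-\omega t})\frac{dt}t\le\tfrac12\operatorname{Var}(W)\,\mathbb EW^{-2}\le\frac{\chi^k}{4\theta}.$$
By (9), $\chi\le1+3.2/r_0$, so $\chi^{k-1}\le e^{3.2/7}<1.58$. Applying (9) again with $B=1.58$ gives $\chi\le1+5.1/\theta$. As $5.1k/\theta<0.284$, it follows that $\chi^k\le1+5.92k/\theta$. Substitution in (11) gives (10). $\square$

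## 5. Overlaps are small above the freezing temperature

Put $\Delta(\theta)=0.008+\frac1{80}\log(\theta/\theta_0)$. In this section and the next we assume
$$\theta\ge\theta_0,\qquad\varphi(\theta)>a(\theta)-\Delta(\theta),\qquad f(\theta)<c.\tag{H}$$

**Lemma 9.** *For every sufficiently small $\varepsilon$ there is $\zeta>0$ such that, whp, two independent Gibbs samples in $G_n$ satisfy*
$$\langle|M\cap M'|>n/40\rangle\le e^{-\zeta n}.$$

*Proof.* Whp the parts have size $n+o(n)$ and $Z\ge e^{n(\varphi(\theta)-o(1))}$. We compute expectations given the part sizes, and pass to whp bounds by Markov's inequality.

Fix a small $\eta>0$. Matchings with $u(M)>\eta n$ contribute at most $\varepsilon^{\eta n}e^{(\theta+o(1))n}$ to $Z$ whp. For small $\varepsilon$ this is exponentially negligible, so we discard them.

For the remaining matchings we use $\varepsilon^{u(M)}\le1$. The number of ways to choose $i$ disjoint tuples from parts of size $s$ is $\binom si^k(i!)^{k-1}$. By Stirling's formula, the uncovered vertices therefore change the exponents below by at most $o_\eta(1)n$. Here $o_\eta(1)$ tends to zero with $\eta$, uniformly in the overlap, for large $n$.

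The expected total weight of pairs with $|M\cap M'|=qn$ is at most
$$e^{o_\eta(1)n}\,(n!)^{k-1}\binom n{qn}\big(((1-q)n)!\big)^{k-1}\Big(\frac\theta{2n^{k-1}}\Big)^{qn}\Big(\frac\theta{n^{k-1}}\Big)^{2(1-q)n}.$$
This equals $\exp\{n(2a(\theta)+G(q)+o_\eta(1))\}$, where
$$G(q)=-q\log q+(k-2)(1-q)\log(1-q)+q(k-1-\log2\theta).$$
By (H), it suffices to exclude those $q\ge1/40$ at which $G(q)+2\Delta(\theta)\ge0$. We have
$$G(q)+2\Delta(\theta)\le g(q)+0.016-\Big(q-\frac1{40}\Big)\log\frac\theta{\theta_0},\tag{12}$$
where $g(q)=-q\log q+5(1-q)\log(1-q)+0.47q$.

The function $g$ is concave on $(0,1/6)$ and convex on $(1/6,1)$. Also
$$g'(0.025)<0,\qquad g(0.025)<-0.019,\qquad g(0.97)<-0.04,\qquad g(1)=0.47.$$
So the right side of (12) is negative on $[0.025,0.97]$. If $\theta\ge2\theta_0$, it is also negative on $[0.97,1]$, because $0.945\log2>0.486$.

It remains to treat $\theta<2\theta_0$ and $q>0.97$. Matchings with $w(M)>2\theta n$ satisfy $e^{-w(M)/\theta}\le e^{-n}e^{-w(M)/(2\theta)}$. Their expected total weight is thus at most $\exp\{n(a(\theta)+\log2-1+o_\eta(1))\}$. Since $\Delta(\theta)<0.02$, we may discard them too.

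For a remaining pair, $M\setminus M'$ and $M'\setminus M$ are edge-disjoint matchings of total weight at most $4\theta n$. Up to $O(\eta n)$ discrepancies, they have the same size $xn$, with $x\le0.03$, and the same vertex set. The expected number of such configurations in the whole hypergraph is at most
$$e^{o_\eta(1)n}\binom n{xn}^k\big((xn)!\big)^{2(k-1)}\frac{(4\theta n^{2-k})^{2xn}}{(2xn)!},$$
and hence at most
$$\exp\big\{n\big(x[(k-4)(\log x-1)+2\log2\theta]+o_\eta(1)\big)\big\}.$$
The square bracket is at most $-4.5(k-4)+2(k-2)+2\log3.4$, which is negative for $k\ge7$. (A related isolation estimate for planted matchings appears in [16].)

So whp every remaining $M$ has at most $e^{o_\eta(1)n}$ remaining partners $M'$ with $q>0.97$. By Lemma 5(3), each partner has weight at most $e^{-n(c/\theta-o_\eta(1))}$. Since $\varphi(\theta)>-c/\theta$, their total Gibbs probability is exponentially small when $\eta$ is small. $\square$

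## 6. Small overlaps imply replica symmetry

**Proposition 10.** *Under (H), $\varphi(\theta)=p(\theta)$.*

*Proof.* The function $\varphi(\theta,\varepsilon)$ is convex in $\log\varepsilon$. Fix a point of differentiability $\varepsilon$ that is small enough for Lemma 9.

The Gibbs expectation of $e^{su(M)}$ is $Z(\varepsilon e^s)/Z(\varepsilon)$. So differentiability and Chernoff's bound show that $u(M)/n$ converges in probability to a constant, which we write as $k\varepsilon m$. The part sizes differ by $o(n)$, so the uncovered fraction of each part tends to $\varepsilon m$.

### Step 1: pinning and cavity identities

Choose $T$ uniformly from $\{0,\dots,\lfloor\log n\rfloor\}$, and let $S$ be a list of $T$ independent uniform vertices. The *state* $\alpha$ of a matching records which vertices of $S$ are uncovered. Let $p_\alpha$ be its Gibbs probability, and put
$$X(\alpha,v)=\varepsilon^{-1}\langle v\text{ is uncovered}\mid\alpha\rangle.$$

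Given $\alpha$, the indicators that $k$ random vertices are uncovered are asymptotically independent. To see this, let $h_t\in[0,\log2]$ be the mean conditional entropy of one such indicator given $t$ others. The mean relative entropy between the conditional joint law and the product of its marginals is $\sum_{i<k}(h_T-h_{T+i})$. Its average over $T$ is $O(1/\log n)$ by telescoping, and Pinsker's inequality applies. The conclusion also holds for vertices drawn from prescribed parts, since this conditions on an event whose probability is bounded below.

Sample independent states $\alpha,\alpha'$. Given $(G_n,S,\alpha,\alpha')$, define three probability measures for each part $j$.

- $\mu_j$ is the law of $(X(\alpha,v),X(\alpha',v))$ for a uniform vertex $v$ of part $j$.
- $\pi_j$ is the first marginal of $\mu_j$.
- $\kappa_j$ is the law of $(Y_\alpha,Y_{\alpha'},\sum_\beta p_\beta Y_\beta)$. Here $Y_\beta=\prod_{i\ne j}X(\beta,v_i)$, with the $v_i$ independent and uniform in their parts.

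These measures live on fixed compact sets. So every sequence $n\to\infty$ has a subsequence along which $(\mu,\kappa)$ converges in law. We work with such a limit, in which each $\pi_j$ has mean $m$.

Given $(\mu,\kappa)$, let $(W,W',\bar W)$ be the Poisson sums with joint marks $(Y,Y',\bar Y)\sim\kappa_j$. We claim that almost surely, for all continuous $g$,
$$\int g\,d\pi_j=\mathbb E\Big[g(1/W)\frac W{\bar W}\,\Big|\,\pi\Big],\tag{13}$$
$$\int g\,d\mu_j=\mathbb E\Big[g(1/W,1/W')\frac{WW'}{\bar W^2}\,\Big|\,\mu\Big],\tag{14}$$
$$\mathbb E\Big[\frac W{\bar W}\sum_\lambda\Big(\frac{\lambda Y_\lambda}W\Big)^2\,\Big|\,\pi\Big]\le\frac1{40}.\tag{15}$$

To prove these, add a vertex $v$ to part $j$ and keep $S$ fixed. Because the part sizes are Poisson, the resulting triple $(G^+,S,v)$ is within $o(1)$ in total variation of $(G_n,S,\text{a uniform vertex of part }j)$. The new edges that meet $S$ have expected total activity $o(1)$ and can be ignored.

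By the asymptotic independence above, the weight of state $\alpha$ is multiplied by $W_\alpha+o(1)$, where
$$W_\alpha=\varepsilon+\sum_{e\ni v}\lambda_eY_\alpha(e),\qquad Y_\alpha(e)=\prod_{v'\in e\setminus v}X(\alpha,v').$$
Put $\bar W=\sum_\beta p_\beta W_\beta$. Up to errors that tend to zero in mean, we have the following in $G^+$.

- State $\alpha$ has probability $p_\alpha W_\alpha/\bar W$.
- The new vertex has $X(\alpha,v)=1/W_\alpha$.
- Given $\alpha$, an edge $e\ni v$ is used with probability $\lambda_eY_\alpha(e)/W_\alpha$.
- At a random old vertex $v'$, the value $X(\alpha,v')$ is unchanged. This uses asymptotic independence for the $k$ vertices of $(e\setminus v)\cup\{v'\}$.

The reweighting factors are at most $1+\varepsilon^{-k}\sum_{e\ni v}\lambda_e$, which has bounded moments. So the errors remain negligible after reweighting.

For continuous $\Phi$, the expectation of $\Phi(\pi)\int g\,d\pi_j$ equals that of $\Phi(\pi)g(X(\alpha,v))$ at a uniform vertex $v$ of part $j$. Evaluating the latter in $G^+$ gives (13). The same calculation with two states gives (14).

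For (15), sample two matchings independently within the same random state. By Lemma 9, whp the probability that they share more than $n/40$ edges is at most
$$\sum_\alpha\min\{p_\alpha,e^{-\zeta n}/p_\alpha\}\le2^Te^{-\zeta n/2}=o(1).$$
Hence the average over $v$ in part $j$ of $\sum_{e\ni v}\langle e\in M\mid\alpha\rangle^2$ is at most $1/40+o(1)$ whp. Multiply by a nonnegative $\Phi(\pi)$ and evaluate in $G^+$ to obtain (15).

Taking $g=1$ and $g(x)=x$ in (13) gives
$$\mathbb E[W/\bar W\mid\pi]=1,\qquad\mathbb E[1/\bar W\mid\pi]=m>0.$$

We also record a consequence of Jensen's inequality, applied to the average over states before taking the limit.

**(J)** We have $\mathbb E[\bar Y\mid\kappa]=m^{k-1}$. Any constant that almost surely bounds $\mathbb E[Y^2\mid\kappa]$ from above also bounds $\mathbb E[\bar Y^2\mid\kappa]$. The same holds for $\mathbb E[W^{-2}\mid\kappa]$ and $\mathbb E[\bar W^{-2}\mid\kappa]$.

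### Step 2: second moments

Condition on $\pi$. This determines the laws of $Y$ and $W$; let $\psi$ be the Laplace exponent of $W$.

Tilt the probability by $W/\bar W$. Then choose a summand of $W$ with probability proportional to its size. Set $x=\lambda Y_\lambda/W$ if the summand is $\lambda Y_\lambda$, and $x=0$ if it is $\varepsilon$. By (15), the mean of $x$ is at most $1/40$.

For $\tau\ge2$, the function $e^{-\tau x/(1-x)}$ is decreasing and convex on $[0,1)$. Therefore
$$\begin{aligned}
e^{-\tau/39}&\le\varepsilon m+\mathbb E\sum_\lambda\frac{\lambda Y_\lambda}{\bar W}\exp\Big(-\frac{\tau\lambda Y_\lambda}{W-\lambda Y_\lambda}\Big)\\
&=\varepsilon m+\theta\,\mathbb E\int_0^1\frac{Ye^{-\tau\lambda Y/W}}{\bar W+\lambda\bar Y}\,d\lambda\\
&\le\varepsilon m+\frac\theta\tau\,\mathbb E\Big[\frac W{\bar W}\big(1-e^{-\tau Y/W}\big)\Big]\\
&\le\varepsilon m+\frac\theta\tau\,\mathbb E(1-e^{-\tau mY})=m\psi'(\tau m).
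\end{aligned}$$
The second line is the Mecke formula, with a fresh mark $(Y,\bar Y)$. The last line uses (13), Jensen's inequality and (7).

It follows that, for all $\tau>0$,
$$m\psi'(\tau m)\ge\frac1{e^{2/39}+\tau/14}.$$
On $[2,39]$, use the convexity of $e^{\tau/39}$ and check the endpoints. For $\tau<2$, use that $\psi'$ is nonincreasing. For $\tau>39$, use that $t\psi'(t)$ is nondecreasing and $39/e>14$.

By (8),
$$\mathbb E[W^{-2}\mid\kappa]\le e^{4/39}\,\Gamma_2(14)\,m^2<1.4m^2.$$
By (J), the same bound holds for $\bar W$. Then (13) and Cauchy–Schwarz give
$$\int x^2\,d\pi_j=\mathbb E[1/(W\bar W)\mid\pi]\le1.4m^2.$$

This bound improves itself. Suppose that almost surely every $\pi_j$ has second moment at most $\chi m^2$. Put $\omega=\varepsilon+\theta m^{k-1}$, so that $m=\mathbb E[1/\bar W]\ge1/\omega$. By (9), (J) and Cauchy–Schwarz,
$$\int x^2\,d\pi_j\le\Gamma_2(\theta/\chi^{k-1})\,m^2.$$
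For $\chi=1.4$ we have $\theta/\chi^{k-1}>16.7$, which improves $\chi$ to $1.21$. For $\chi=1.21$ we have $\theta/\chi^{k-1}>40$, which improves it to $1.08$. By symmetry, the same bound holds for the second marginals of $\mu$.

### Step 3: all states agree

Let $d$ be the essential supremum of $m^{-2}\max_j\int(x-x')^2\,d\mu_j$. By Step 2 and (J), Lemma 7 applies given $(\mu,\kappa)$. So (14) gives
$$\int(x-x')^2\,d\mu_j=\mathbb E\Big[\frac{(W-W')^2}{WW'\bar W^2}\,\Big|\,\mu\Big]\le\frac{0.86\,d}{\omega^2}\le0.86\,dm^2.$$
Hence $d=0$.

Before the limit, $\mathbb E|Y-\bar Y|\le\mathbb E|Y-Y'|$ by Jensen's inequality. So in the limit $\bar Y=Y$ and $\bar W=W$. Identity (13) now says that $\pi\in\mathcal S(\theta,\varepsilon)$ almost surely.

### Step 4: the free energy

Differentiate $P(n)$ through both the vertex intensity $n$ and the edge rate $n^{1-k}$. This gives
$$P'(n)=\sum_j\mathbb EF(\nu_j)-(k-1)\theta\,n^{-k}\,\mathbb E\sum_{v_1,\dots,v_k}\ell\big(Q(\{v_1,\dots,v_k\})\big).$$
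By Step 1, the $j$th term of the first sum tends to the corresponding $\mathbb E\log\bar W$. At a random tuple, Steps 1 and 3 give, with errors in mean,
$$Q(\{v_1,\dots,v_k\})=\sum_\beta p_\beta\prod_iX(\beta,v_i)+o(1)=\prod_iX(\alpha,v_i)+o(1).$$
So $P'(n)\to\mathbb E\mathcal B(\pi)$ along our subsequence.

Thus every limit point of $P'(n)$ lies between the infimum and the supremum of $\mathcal B$ on $\mathcal S(\theta,\varepsilon)$. The same is then true of $\varphi(\theta,\varepsilon)=\lim P(n)/n$. Let $\varepsilon\downarrow0$ through points of differentiability and apply Lemma 8. $\square$

## 7. Proof of Theorem 2

Lemma 8 gives existence and uniqueness of the solution of (1).

By Lemma 5(1), $f(\theta)\to-\infty$ as $\theta\to\infty$. So $\theta_s=\inf\{\theta>0:f(\theta)<c\}$ is finite. Put $\theta_1=\max\{\theta_0,\theta_s\}$ and
$$U=\{\theta>\theta_1:a(\theta)-\varphi(\theta)<\Delta(\theta)\}.$$

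The set $U$ is open. It is nonempty, because $a-\varphi$ is nonincreasing and $\Delta(\theta)\to\infty$. On $U$, Proposition 10 and (10) give
$$a-\varphi=a-p\le0.9/\theta_0<0.008\le\Delta.$$
By continuity, $U$ is also closed in $(\theta_1,\infty)$. Hence $U=(\theta_1,\infty)$, and $f=f_{\rm RS}$ on $[\theta_1,\infty)$.

Suppose that $\theta_1=\theta_0$. Then (10) and $\varphi\le a$ give
$$f(\theta_0)\le-\theta_0a(\theta_0)+0.9<0.989\,e^{k-2}+0.9<e^{k-2}\le f(e^{k-2}).$$
This is impossible, because $f$ is nonincreasing and $\theta_0<e^{k-2}$. So $\theta_s>\theta_0$.

We conclude that $f=f_{\rm RS}$ on $[\theta_s,\infty)$ and that $f=c=f_{\rm RS}(\theta_s)$ on $(0,\theta_s]$. By Lemma 4, $f_{\rm RS}\le f\le c$ on $[\theta_0,\infty)$. Hence $c_k=\max_{\theta\ge\theta_0}f_{\rm RS}(\theta)$.

Finally, $-\theta a(\theta)\le e^{k-2}$ for every $\theta$, and $\ell(x)\le x-x^2/4+x^3/9$ for $0<x<1$. So (4) and (10) give
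$$e^{k-2}+\frac14-\frac{e^{2-k}}9\ \le\ c_k\ \le\ e^{k-2}+\frac14+\frac{1.5k^2}{\theta_0}.\qquad\blacksquare$$
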